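\documentclass{amsart}
\usepackage{amssymb,booktabs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\title[Optimal spherical codes with $2n+1$ and $2n+2$ points]{Optimal spherical codes with $2n+1$ and $2n+2$ points in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52C17, 05C50, 94B65}

\begin{document}

\begin{abstract}
We prove that the conjectured optimal spherical code with $2n+1$ points in $\R^n$, described by Ericson and Zinoviev, is optimal and unique for all sufficiently large $n$. For $2n+2$ points and large $n$ we show that the maximal inner product is at least $1/(n+2)$. This bound is attained in a set of dimensions of density one, and up to $O(n^{-3})$ in all dimensions. The proofs use an asymptotic analysis in $n$ of the Gram matrix.
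\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most optimality proofs for spherical codes in high dimensions come from the linear programming bound \cite{DGS,Lev}. When this bound is not sharp, one can add constraints involving more than two points, as in the three-point bound of Bachoc and Vallentin \cite{BV08} and the Lasserre hierarchy \cite{LV}. These bounds have mostly been applied one dimension at a time; see, e.g., \cite{BV09,CLL}. De Laat, Machado, and de Muinck Keizer \cite{LMM} showed that constraints indexed by pairs of points can be analyzed with the dimension as a parameter, and obtained bounds on equiangular lines that hold in all large dimensions. In this paper we study the first open cases of the spherical code problem.

Let $s(n,N)$ be the least $s$ for which there are $N$ unit vectors in $\R^n$ with pairwise inner products at most $s$. For $N\le 2n$ this number has been known since the 1950s: it is $-1/(N-1)$ for $2\le N\le n+1$ and $0$ for $n+2\le N\le 2n$; see \cite{Ran}. For $N=2n+1$ and $N=2n+2$, the case $n=3$ was solved in 1951 by Sch\"utte and van der Waerden \cite{SW}. In 2009 Bachoc and Vallentin proved $s(4,10)=1/6$ \cite{BV09}. We know of no earlier solution for either size in any dimension $n\ge5$. For fixed $k\ge1$, Levenshtein's bound \cite{Lev} gives a lower bound on $s(n,2n+k)$ of order $n^{-2}$. Balla \cite{Bal} obtained the correct order $n^{-1}$, but not the correct constant.

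For $2n+1$ points there is a conjectured optimum, given in Example~5.10.4 of the book by Ericson and Zinoviev \cite{EZ}; see also \cite[Section~1]{CLL}. It consists of a pole and two regular simplices in parallel hyperplanes. Its maximal inner product $s_n$ is the unique solution $s\in(0,1)$ of
\begin{equation}\label{eq:sn}
(n-1)s(1+h)=\sqrt{(1-s^2)(1-h^2)},\qquad h=\sqrt{\frac{1+(n-1)s}{n}}.
\end{equation}
Our main result proves the conjecture in all but finitely many dimensions.

\begin{theorem}\label{thm:odd}
For all sufficiently large $n$ we have $s(n,2n+1)=s_n$, and the Ericson--Zinoviev code is the unique optimal code up to isometry.
\end{theorem}

For $2n+2$ points, Cohn, de Laat, and Leijenhorst \cite{CLL} point out that not even a general conjecture is available. We prove the following.

\begin{theorem}\label{thm:even}
For all sufficiently large $n$ we have
\[
\frac1{n+2}\le s(n,2n+2)\le\frac1{n+2}+O(n^{-3}).
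\]
The first inequality is an equality whenever $n+1$ is divisible by a prime power congruent to $1$ modulo $4$, and hence for a set of $n$ of density one.
\end{theorem}

We also characterize the codes attaining $1/(n+2)$, and we show that the leading term changes at $2n+3$ points. The results are listed in Table~\ref{table:results}. We have not computed the dimension beyond which the theorems hold, and the conjecture remains open below it.

\begin{table}[ht]
\begin{tabular}{@{}lll@{}}
\toprule
$N$ & $s(n,N)$ & Reference\\
\midrule
$2n$ & $0$ & \cite{Ran}\\
$2n+1$ & $s_n=1/(n+\sqrt{2n}+O(1))$ & Theorem~\ref{thm:odd}\\
$2n+2$ & $1/(n+2)+O(n^{-3})$ & Theorem~\ref{thm:even}\\
$2n+3$ & at least $(\pi^2/8-o(1))/n$ & Proposition~\ref{prop:pairs}\\
\bottomrule
\end{tabular}
\medskip
\caption{The optimal inner product for large $n$.}
\label{table:results}
\end{table}

We use the following normalization. Given a code with inner products at most $s\in(0,1)$, set $\tau=s/(1-s)$ and divide all vectors by $\sqrt{1-s}$. The resulting set $X\subseteq\R^n$ has Gram matrix
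\[
H=I-B+\tau J,
\]
where $J$ is the all-ones matrix and $B$ is symmetric and entrywise nonnegative with zero diagonal. We call such a set a \emph{$\tau$-code}. The entry $B(x,y)$ is the slack in the constraint for $x$ and $y$. For $x\ne y$ we have
\begin{equation}\label{eq:sumdiff}
|x+y|^2=2(1+2\tau-B(x,y))\quad\text{and}\quad |x-y|^2=2+2B(x,y).
\end{equation}

In \cite{LMM}, invariant positive kernels on pairs of points are constructed from representations of $\mathrm{GL}(2)$. For the tautological representation this amounts to attaching to a pair $(p,q)$ the vectors $p+q$ and $p-q$, which are even and odd under exchanging the two points. The same vectors appear in our proofs. As in \cite{LMM}, we first find the behavior as $n\to\infty$ and then obtain an exact statement for all large $n$. We do not solve a semidefinite program, however, and we use the rank of $H$ directly.

Several ideas come from earlier work. The use of the trace of a cube goes back to Rosenfeld \cite{Ros}, and it appears with one exceptional eigenvalue in \cite{Pol} and for spherical codes in \cite{Bal}. Splitting a linear dependency into its positive and negative parts is the classical approach to $N\le 2n$; see, e.g., \cite{Kup}. Bukh and Cox \cite{BC} bound antipodal codes through first moments of the space of dependencies.

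In Section~\ref{sec:constructions} we give the constructions. In Section~\ref{sec:moments} we use three- and four-point constraints to show that most points have a nearly antipodal partner, and in Section~\ref{sec:pairs} we show that at most one point has none. In Sections~\ref{sec:even} and~\ref{sec:odd} we prove the exact bounds.

\section{The constructions}\label{sec:constructions}

In this section we prove the upper bounds in Theorems~\ref{thm:odd} and~\ref{thm:even}. Throughout the paper $\one$ is the all-ones vector, $|\cdot|$ and $|\cdot|_1$ are the Euclidean and $\ell_1$ norms, and $\|\cdot\|$ is the operator norm.

\subsection{The Ericson--Zinoviev code}
Let $e$ be a unit vector, and let $u_1,\dots,u_n$ be unit vectors forming a regular simplex in $e^\perp$. With $s$ and $h$ as in \eqref{eq:sn}, the code consists of $e$ and the points
\[
p_i=se+\sqrt{1-s^2}\,u_i,\qquad q_i=-he-\sqrt{1-h^2}\,u_i.
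\]
We have $e\cdot p_i=q_i\cdot q_j=p_i\cdot q_j=s$ for $i\ne j$, and the other inner products between distinct points are smaller.

As $s$ goes from $0$ to $1$, the left side of \eqref{eq:sn} increases from $0$ and the right side decreases to $0$, so $s_n$ is well defined. Since $s_n\le 1/(n-1)$, we have $h=O(n^{-1/2})$ and $(n-1)s_n=1-h+O(1/n)$. Hence $h=\sqrt{2/n}+O(1/n)$, and $\tau=s_n/(1-s_n)$ satisfies
\begin{equation}\label{eq:tau}
1/\tau=n+\sqrt{2n}+O(1).
\end{equation}

Now rescale to a $\tau$-code and let $\beta_0=B(p_i,q_i)$. By \eqref{eq:sumdiff} we have $\beta_0\le1+2\tau$ and $\beta_0\to1$. The vectors $\sum_i p_i$ and $\sum_i q_i$ point in the directions $e$ and $-e$, and their lengths are
\begin{equation}\label{eq:ab}
a_0=\frac{\tau n}{\sqrt{1+\tau}}\quad\text{and}\quad b_0=\sqrt{n+\tau n^2}.
\end{equation}
Taking their inner product gives
\begin{equation}\label{eq:beta0}
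n\beta_0=\tau n^2+a_0b_0.
\end{equation}

\subsection{Pairs of dual simplices}
Let $m=n+1$. The value $s=1/(n+2)$ corresponds to $\tau=1/m$.

\begin{proposition}\label{prop:dual}
Let $A$ and $A'$ be symmetric, nonnegative $m\times m$ matrices with zero diagonal and all row sums equal to $2$. Suppose that $(I-A)(I-A')=I$ and that $I-A$ is positive definite on $\one^\perp$. Then
\[
\begin{pmatrix} I-A&-I\\-I&I-A'\end{pmatrix}+\frac1mJ
\]
is the Gram matrix of a $(1/m)$-code with $2n+2$ points in $\R^n$. Such matrices exist if $m$ is divisible by a prime power $\nu\equiv1\pmod 4$.
\end{proposition}

\begin{proof}
The displayed matrix annihilates $(\one,0)$ and $(0,\one)$. Let $u\perp\one$ be an eigenvector of $I-A$ with eigenvalue $\lambda>0$. On the span of $(u,0)$ and $(0,u)$ the matrix acts as $\left(\begin{smallmatrix}\lambda&-1\\-1&1/\lambda\end{smallmatrix}\right)$. It is therefore positive semidefinite of rank $m-1=n$.

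For $m=\nu$, let $A$ and $A'$ be $4/(\nu-1)$ times the adjacency matrices of the Paley graph and its complement. These graphs have degree $(\nu-1)/2$, and on their common eigenspaces in $\one^\perp$ they have eigenvalues $(-1\pm\sqrt\nu)/2$ and $(-1\mp\sqrt\nu)/2$. The corresponding eigenvalues of $I-A$ and $I-A'$ are $(\sqrt\nu\mp1)/(\sqrt\nu\pm1)$ and its reciprocal. For $m=\nu l$, take the Kronecker products of $A$ and $A'$ with the $l\times l$ matrix $J/l$. This only adds common eigenvectors with eigenvalue $0$.
\end{proof}

For $m=5$ this is the code of \cite{BV09}. We make no claim of novelty for the codes obtained from Paley graphs, only for their optimality. In the remaining dimensions we perturb the case $\nu=5$.

\begin{proposition}\label{prop:approx}
We have $s(n,2n+2)\le 1/(n+2)+O(n^{-3})$.
\end{proposition}

\begin{proof}
The five vectors in $\R^m$ with $i$th entries $1$, $\cos(2\pi li/5)$, and $\sin(2\pi li/5)$, for $l=1,2$, have Gram matrix $I+O(1/m)$ after normalization. The Gram--Schmidt process therefore gives orthogonal projections $E_1$ and $E_2$ onto mutually orthogonal planes in $\one^\perp$ with
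\[
(E_l)_{ij}=\frac2m\cos\frac{2\pi l(i-j)}5+O(m^{-2}).
\]
Let $\rho=(3+\sqrt5)/2$ and
\[
\Gamma_t=I-J/m+(\rho^t-1)E_1+(\rho^{-t}-1)E_2,
\]
so that $\Gamma_t\Gamma_{t'}=\Gamma_{t+t'}$. The columns of $\Gamma_{t/2}$ and $-\Gamma_{-t/2}$ are $2m$ vectors in $\one^\perp\cong\R^n$. Their Gram matrix has diagonal blocks $\Gamma_{\pm t}$ and off-diagonal blocks $J/m-I$. Uniformly for $|t|\le1$ we have
\[
(\Gamma_t-I)_{ij}=\frac{\gamma_{i-j}(t)-1}m+O(m^{-2}),
\]
where
\[
\gamma_d(t)=2(\rho^t-1)\cos\frac{2\pi d}5+2(\rho^{-t}-1)\cos\frac{4\pi d}5.
\]
Here $\gamma_d(-t)=\gamma_{2d}(t)$. At $t=1$ we have $\gamma_0=\gamma_{\pm1}=2$ and $\gamma_{\pm2}=-3$, and $\gamma_0$ and $\gamma_{\pm1}$ have positive derivative. Take $t=1-c/m$ with $c$ a large constant. Then all inner products between distinct vectors are at most $1/m$, and all squared lengths are $1+1/m+O(m^{-2})$. Normalizing the vectors gives the result.
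\end{proof}

\section{Three- and four-point constraints}\label{sec:moments}

In this section we show that $B$ is close to the adjacency matrix of a perfect matching. From now on we fix $k\in\{1,2,3\}$ and consider a sequence of $\tau$-codes $X\subseteq\R^n$ with
\[
n\to\infty,\qquad N=|X|=2n+k,\qquad 0<\tau\le2/n.
\]
Asymptotic notation refers to this sequence and is uniform over points and indices. To prove a statement for all large $n$, it suffices to prove that it eventually holds along every such sequence.

\begin{lemma}\label{lem:moments}
We have $\|B\|=O(1)$ and $\|H\|=O(1)$. Moreover, with $M_x=\max_yB(x,y)$,
\[
\sum_{x\in X}(1+2\tau-M_x)=O(1),
\]
and all terms of this sum are nonnegative.
\end{lemma}

\begin{proof}
Since $H$ is positive semidefinite, the largest eigenvalue of $B$ is at most $1+\tau N$. As $B$ is nonnegative, this bounds $\|B\|$, and hence $\|H\|$. The form $I-B$ is positive semidefinite on $\one^\perp$, so at most one eigenvalue of $B$ exceeds $1$. The rank of $I-B=H-\tau J$ is at most $n+1$, so the eigenvalue $1$ has multiplicity at least $n$. Remove $n$ copies of it, and let $\mu$ range over the remaining $n+k$ eigenvalues. From $\tr B=0$ we get $\sum_\mu(\mu+1)=k$.

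Let $\varphi(t)=(t+1)^2(2-t)=2+3t-t^3$. The three-point constraint $\tr B^3\ge0$ gives $\tr\varphi(B)\le2N$. Since $\varphi(1)=4$, this means $\sum_\mu\varphi(\mu)\le2k$. We have $\varphi(\mu)\ge(\mu+1)^2$ for $\mu\le1$, and the possible exceptional eigenvalue is bounded, so $\sum_\mu(\mu+1)^2=O(1)$. Expanding $\mu^2$ and $\mu^4$ around $-1$ now gives
\[
\tr B^2=N+O(1)\quad\text{and}\quad\tr B^4=N+O(1).
\]

Let $D_x=\sum_yB(x,y)^2$. Then $\sum_xD_x^2\ge\sum_x(2D_x-1)=N+O(1)$. In the four-point sum $\tr B^4$ we keep only the closed walks $(x_0,x_1,x_2,x_3)$ with $x_0=x_2$ or $x_1=x_3$. This gives
\[
\tr B^4\ge2\sum_xD_x^2-\sum_{x,y}B(x,y)^4\ge\frac32\sum_xD_x^2-\frac12\sum_xM_x^4,
\]
where we used $\sum_yB(x,y)^4\le M_x^2D_x\le(M_x^4+D_x^2)/2$. Hence $\sum_xM_x^4\ge N-O(1)$. By \eqref{eq:sumdiff} we have $M_x\le1+2\tau$, and therefore
\[
\sum_xM_x\ge(1+2\tau)^{-3}\sum_xM_x^4\ge N-O(1).\qedhere
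\]
\end{proof}

We will often use the bound on $\|H\|$ in the form
\begin{equation}\label{eq:frame}
\sum_{y\in X}(z\cdot y)^2=O(|z|^2)\qquad\text{for } z\in\R^n.
\end{equation}

\section{Asymptotic analysis of the pairs}\label{sec:pairs}

In this section we determine how many points have no nearly antipodal partner.

Fix $0<\eta\le1/10$, and call $\{x,y\}$ a \emph{pair} if $B(x,y)\ge1-\eta$. For large $n$ distinct pairs are disjoint. Indeed, by \eqref{eq:sumdiff} two partners $y\neq y'$ of $x$ would satisfy
\[
\sqrt2\le|y-y'|\le|x+y|+|x+y'|\le2\sqrt{2\eta+4\tau}.
\]
Let $\{p_i,q_i\}$, for $1\le i\le m$, be the pairs, and set
\[
\beta_i=B(p_i,q_i),\qquad v_i=p_i+q_i,\qquad \delta_i=1+2\tau-\beta_i=|v_i|^2/2.
\]
We call the other $r=N-2m$ points \emph{single}. Lemma~\ref{lem:moments} gives $r=O(1)$ and $\sum_i\delta_i=O(1)$.

\begin{proposition}\label{prop:pairs}
The following statements hold.
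\begin{enumerate}
\item If $k=3$, then $\liminf n\tau\ge\pi^2/8$.
\item If $k=2$ and $1/\tau\ge n$, then eventually $r=0$.
\item If $k=1$ and $1/\tau\ge n+\sqrt n$, then eventually $r=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
If a statement fails, then it fails along a subsequence on which $r$ is constant and the Gram matrix of the single points converges. We pass to such a subsequence. The limit matrix is positive semidefinite, with unit diagonal and off-diagonal entries in $[-1+\eta,0]$. Decompose it into irreducible diagonal blocks, and let $t$ be the number of singular blocks. Each of these has size at least $3$, so $r\ge3t$. By the Perron--Frobenius theorem, the kernel of a singular block is spanned by a positive vector. Deleting one point from each singular block thus leaves a set $E$ of $r-t$ single points whose Gram matrix has a positive definite limit.

Consider the space of all $(f,g)\in\R^m\times\R^E$ with
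\begin{equation}\label{eq:dependency}
\sum_if_i(p_i-q_i)+\sum_{x\in E}g_xx=0.
\end{equation}
Its dimension $d$ satisfies
\begin{equation}\label{eq:d}
d\ge m+r-t-n=\frac{k+r}2-t\ge\frac k2+\frac r6.
\end{equation}
By the choice of $E$ and the bound on $\|H\|$, every solution has $|g|=O(|f|)$. In particular, the map $(f,g)\mapsto f$ is injective.

Write \eqref{eq:dependency} as $\sum_{x\in X}w(x)x=0$, and let $w_+$ and $w_-$ be the positive and negative parts of $w$. Then
\[
0\le\Big|\sum_xw_+(x)x\Big|^2=w_+^\tp Hw_-=\tau|w_+|_1|w_-|_1-w_+^\tp Bw_-,
\]
which implies
\begin{equation}\label{eq:radon}
\sum_i\beta_if_i^2\le\tau\big(|f|_1+|g|_1\big)^2.
\end{equation}

Suppose $d\ge2$, and take solutions whose first components $f'$ and $f''$ are orthonormal. The average over $\theta$ of $|f'\cos\theta+f''\sin\theta|_1$ is
\[
\frac2\pi\sum_i\sqrt{(f_i')^2+(f_i'')^2}\le\frac{\sqrt{8m}}\pi.
\]
So some solution has $|f|=1$ and $|f|_1\le\sqrt{8m}/\pi$, and \eqref{eq:radon} gives
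\[
\liminf n\tau\ge(1-\eta)\pi^2/8>1.
\]
By \eqref{eq:d} we have $d\ge2$ if $k=3$, and also if $k=2$ and $r>0$. This proves (2), and it proves (1) because $\eta$ can be taken arbitrarily small.

In (3) we must have $d=1$. Then $3t\le r\le2t+1$ with $r$ odd, so it remains to exclude $r=3$ and $t=1$. In this case there are positive constants $\alpha_j$ such that the single points $e_1,e_2,e_3$ satisfy $|z|=o(1)$ for $z=\sum_j\alpha_je_j$. For every paired point $y$ we have
\[
\sum_j\alpha_jB(e_j,y)=\tau\sum_j\alpha_j-z\cdot y.
\]
The terms on the left are nonnegative, so \eqref{eq:frame} gives $\sum_{y\text{ paired}}B(e_j,y)^2=o(1)$ for each $j$. Take a solution of \eqref{eq:dependency} with $\sum_i\beta_if_i^2=1$. Then
\[
e_j\cdot\sum_{x\in E}g_xx=\sum_if_i\big(B(e_j,p_i)-B(e_j,q_i)\big)=o(1),
\]
and hence $|g|=o(1)$. The Cauchy--Schwarz inequality gives $|f|_1^2\le\sum_i1/\beta_i=n+O(1)$. Now \eqref{eq:radon} gives $1/\tau\le n+o(\sqrt n)$, a contradiction.
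\end{proof}

For the rest of the paper we are in case (2) or (3), so that $m=n+1$ or $m=n$. The proposition holds for every $\eta$, and decreasing $\eta$ can only remove pairs. Hence
\begin{equation}\label{eq:delta}
\max_i\delta_i=o(1)\quad\text{and}\quad\sum_i\delta_i=O(1).
\end{equation}
For $y\notin\{p_i,q_i\}$ we have $B(p_i,y)+B(q_i,y)=2\tau-v_i\cdot y$, so by \eqref{eq:frame}
\begin{equation}\label{eq:rows}
\sum_{y\notin\{p_i,q_i\}}\big(B(p_i,y)+B(q_i,y)\big)^2=o(1).
\end{equation}
Define the $m\times m$ matrices
\[
B_P=(B(p_i,p_j)),\qquad B_Q=(B(q_i,q_j)),\qquad W=(B(p_i,q_j)).
\]
Write $W=\Delta+C$ with $\Delta=\diag(\beta_i)$, so that $C$ is nonnegative with zero diagonal.

Given $f\in\R^m$ with $f_i\ge0$ and $\sum_if_i=m$, we set
\[
P=\sum_if_ip_i,\qquad Q=\sum_if_iq_i,\qquad V=|f-\one|^2=|f|^2-m.
\]
Since $f_i^2\le2+2(f_i-1)^2$, for all nonnegative numbers $\xi_i$ we have
\begin{equation}\label{eq:weights}
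\sum_i\xi_if_i^2\le2\sum_i\xi_i+2V\max_i\xi_i.
\end{equation}

\begin{lemma}\label{lem:rowsums}
Suppose $V=O(1)$, and suppose $P\cdot x\ge-O(1)$ and $Q\cdot x\ge-O(1)$ for all paired points $x$. Then the row and column sums of $B_Q$ and $W$ are $O(1)$, and
\[
\one^\tp A\one=O(f^\tp Af+V)\qquad\text{for }A\in\{B_Q,C\}.
\]
\end{lemma}

\begin{proof}
For a paired point $x$ we have
\[
\sum_jB(x,p_j)f_j\le\tau m+\max_jf_j-P\cdot x\le O(1).
\]
Replacing $f$ by $\one$ changes the left side by at most $\|B\|\sqrt V$. The same holds with $q_j$ in place of $p_j$, which bounds the row and column sums. At most $4V$ indices have $f_i<1/2$, so their rows and columns contribute $O(V)$ to $\one^\tp A\one$. The other entries contribute at most $4f^\tp Af$.
\end{proof}

\section{The exact bound for $2n+2$ points}\label{sec:even}

In this section we show that, for large $n$, every $\tau$-code with $2n+2$ points and $\tau=1/(n+1)$ has the form given in Proposition~\ref{prop:dual}. In such a code $B(p_i,q_j)=0$ for $i\ne j$, so its maximal inner product before rescaling is exactly $1/(n+2)$. Together with Section~\ref{sec:constructions} this proves Theorem~\ref{thm:even}. The density statement holds because the integers with no prime factor congruent to $1$ modulo $4$ have density zero.

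By Proposition~\ref{prop:pairs} there are $m=n+1$ pairs, so the vectors $p_i-q_i$ are linearly dependent. After exchanging $p_i$ and $q_i$ where necessary, there is an $f\ge0$ with $\sum_if_i=m$ and $P=Q$. Expanding $|P|^2=P\cdot Q$ and using $\tau m^2=m$ gives
\begin{equation}\label{eq:maineven}
|P|^2+V+f^\tp Cf=\sum_i(1-\beta_i)f_i^2.
\end{equation}
We will show that the right side is at most $o(1)$ times the left side.

By \eqref{eq:delta} and \eqref{eq:weights} the right side is at most $O(1)+o(V)$, so each term on the left is $O(1)$. Lemma~\ref{lem:rowsums} gives
\[
\sigma:=\one^\tp C\one=O(f^\tp Cf+V)=O(1).
\]
By \eqref{eq:rows} the entries of $C$ are $o(1)$, so the sum of their squares is $o(1)$. Hence $\|W-I\|=o(1)$, and $W$ is invertible. The matrix
\[
I-B=\begin{pmatrix}I-B_P&-W\\-W^\tp&I-B_Q\end{pmatrix}
\]
has rank at most $m$, so its second block row is $-(I-B_Q)W^{-1}$ times the first. Using $W^{-1}=\Delta^{-1}-\Delta^{-1}CW^{-1}$ we obtain
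\begin{equation}\label{eq:schureven}
W^\tp=(I-B_Q)W^{-1}(I-B_P)=(I-B_Q)\Delta^{-1}(I-B_P)-YCZ,
\end{equation}
where $Y=(I-B_Q)\Delta^{-1}$ and $Z=W^{-1}(I-B_P)$.

Since $B_P$ and $B_Q$ are nonnegative with zero diagonal, the diagonal of \eqref{eq:schureven} gives $\beta_i\ge1/\beta_i-(YCZ)_{ii}$. Therefore $(1-\beta_i)_+\le|(YCZ)_{ii}|$. By \eqref{eq:rows}, the $j$th column of $Y$ and the $j$th row of $Z$ are at Euclidean distance $o(1)$ from the $j$th standard basis vector. It follows that
\begin{equation}\label{eq:defecteven}
\sum_i(1-\beta_i)_+\le\sum_{j\ne l}C_{jl}\sum_i|Y_{ij}||Z_{li}|\le o(1)\,\sigma.
\end{equation}
By \eqref{eq:delta} and \eqref{eq:weights}, the right side of \eqref{eq:maineven} is thus at most $o(1)(f^\tp Cf+V)$. For large $n$ this forces $P=Q=0$, $f=\one$, and $C=0$.

Now \eqref{eq:defecteven} gives $\beta_i\ge1$ for all $i$, and then \eqref{eq:maineven} gives $\beta_i=1$. So $W=I$, and by \eqref{eq:schureven} the matrices $I-B_P$ and $I-B_Q$ are inverse to each other. The equations $P\cdot p_i=Q\cdot q_i=0$ say that $B_P$ and $B_Q$ have row sums $2$. Finally, $I-B_P$ preserves $\one^\perp$ and is positive semidefinite and invertible there, so it is positive definite there. Hence the code has the required form.\qed

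\section{The exact bound for $2n+1$ points}\label{sec:odd}

In this section we prove Theorem~\ref{thm:odd}. Let $\tau=s_n/(1-s_n)$. We have to show that, for large $n$, every $\tau$-code with $2n+1$ points is isometric to the rescaled Ericson--Zinoviev code. By \eqref{eq:tau} and Proposition~\ref{prop:pairs}, such a code has $m=n$ pairs and one single point $e$.

\subsection{The main inequality}
The $n+1$ vectors $p_i-q_i$ and $e$ are linearly dependent. After exchanging $p_i$ and $q_i$ where necessary, there are $f\ge0$ with $\sum_if_i=n$ and a scalar $g\ge0$ such that $P-Q=ge$. With $\hat e=e/|e|$ we can therefore write
\[
P=z+a\hat e,\qquad Q=z-b\hat e,\qquad z\perp e,\qquad a+b=g|e|\ge0.
\]
Set $S_Q=f^\tp B_Qf$ and $S_C=f^\tp Cf$, and recall $a_0$ and $b_0$ from \eqref{eq:ab}. Expanding $P\cdot e$, $|Q|^2$, and $P\cdot Q$ gives $a\le a_0$, $b^2\le b_0^2+V-S_Q$, and
\begin{equation}\label{eq:PQ}
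|z|^2+\sum_i\beta_if_i^2+S_C=\tau n^2+ab.
\end{equation}
If $b<0$, then $a>0$ and $ab<0$. So in all cases
\[
ab\le a_0|b|\le a_0\frac{b_0^2+b^2}{2b_0}\le a_0b_0+\kappa(V-S_Q),
\]
where
\[
\kappa=\frac{a_0}{2b_0}=\frac{1+o(1)}{\sqrt{8n}}.
\]
Combining this with \eqref{eq:beta0}, \eqref{eq:PQ}, and $|f|^2=n+V$, we obtain
\begin{equation}\label{eq:mainodd}
|z|^2+(\beta_0-\kappa)V+S_C+\kappa S_Q\le\sum_i(\beta_0-\beta_i)f_i^2.
\end{equation}
The coefficient of $S_Q$ has order $n^{-1/2}$, so we need a finer estimate of the right side than in Section~\ref{sec:even}.

\subsection{Bounds on the slacks}
Since $\beta_0-\beta_i\le\delta_i$, the right side of \eqref{eq:mainodd} is at most $O(1)+o(V)$ by \eqref{eq:delta} and \eqref{eq:weights}. Hence $|z|$, $V$, and $S_C$ are $O(1)$, while $S_Q$ and $b$ are $O(\sqrt n)$. It also follows that $\sum_i\beta_if_i^2\ge n-O(1)$, so \eqref{eq:PQ} and \eqref{eq:tau} give
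\[
ab\ge n-\tau n^2-O(1)>0.
\]
As $a+b\ge0$, we have $0<a\le a_0$ and $b>0$. Thus $|P|=O(1)$ and $g=O(\sqrt n)$. For every paired point $x$ we get $P\cdot x=O(1)$ and $Q\cdot x\ge P\cdot x-g\tau\ge-O(1)$, so Lemma~\ref{lem:rowsums} applies. Let $\sigma_i$ be the $i$th row sum of $B_Q+C$ and let $\sigma=\sum_i\sigma_i$. Then
\begin{equation}\label{eq:sigma}
\sigma_i=O(1)\quad\text{and}\quad\sigma=O(S_Q+S_C+V)=O(\sqrt n).
\end{equation}

\begin{lemma}
We have $\|B_Q\|=o(1)$.
\end{lemma}

\begin{proof}
Let $L$ be the set of indices with $\sigma_i>n^{-1/4}$, so that $|L|=O(n^{3/4})$. For $i\ne j$ we have $v_i\cdot v_j\le4\tau-(B_Q)_{ij}$. For a nonnegative unit vector $u$ supported on $L$, positivity of the kernel $v_i\cdot v_j$ gives
\[
0\le\Big|\sum_iu_iv_i\Big|^2\le2\max_i\delta_i+4\tau|L|-u^\tp B_Qu.
\]
By the Perron--Frobenius theorem, the $L\times L$ block of $B_Q$ has norm $o(1)$. The rows outside $L$ form a matrix with row sums at most $n^{-1/4}$ and column sums $O(1)$, which has norm $O(n^{-1/8})$. By symmetry the same bound holds for the remaining block.
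\end{proof}

The matrix $K=(I-B_Q)^{-1}=\sum_{j\ge0}B_Q^j$ therefore satisfies $\|K-I\|=o(1)$, and $K\ge I+B_Q$ entrywise. Let $c_i$ be the $i$th row of $W$, viewed as a column vector, and set
\[
\omega=K\one,\qquad T=1/\tau+\one^\tp\omega,\qquad U=\one+W\omega.
\]
Note that $\omega_i\ge1$ and $T\ge n$.

The Gram matrix $K^{-1}+\tau J$ of $q_1,\dots,q_n$ is positive definite, so these vectors form a basis of $\R^n$. Its inverse is $K-\omega\omega^\tp/T$. The inner products of $p_i$ with this basis form the vector $\tau\one-c_i$, and $\omega^\tp(\tau\one-c_i)=\tau T-U_i$. Hence
\[
p_i\cdot p_j=(\tau\one-c_i)^\tp\Big(K-\frac{\omega\omega^\tp}T\Big)(\tau\one-c_j)=\tau+c_i^\tp Kc_j-\frac{U_iU_j}T,
\]
that is,
\begin{equation}\label{eq:schurodd}
c_i^\tp Kc_j-\frac{U_iU_j}T=(I-B_P)_{ij}.
\end{equation}

\begin{lemma}\label{lem:entries}
The entries of $\omega$ are $O(1)$, and the entries of $B_Q$ and $C$ are $O(1/n)$.
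\end{lemma}

\begin{proof}
For $i\ne j$ we have $c_i^\tp Kc_j\ge\beta_jC_{ij}+\beta_i\beta_j(B_Q)_{ij}$, and the right side of \eqref{eq:schurodd} is nonpositive. Therefore
\begin{equation}\label{eq:entries}
(B_Q+C)_{ij}\le2U_iU_j/n.
\end{equation}
Let $\Omega=\max_i\omega_i\ge1$. The row sums of $W$ are bounded, so $U_i=O(\Omega)$. The norms of $W$ and $K$ are bounded, so $|U|=O(\sqrt n)$. By \eqref{eq:entries}, every row of $B_Q$ has Euclidean norm $O(\Omega/\sqrt n)$. Since $|\omega-\one|=o(\sqrt n)$, the identity
\[
\omega=\one+B_Q\one+B_Q(\omega-\one)
\]
gives $\Omega\le O(1)+o(\Omega)$. Hence $\Omega=O(1)$, and the second claim follows from \eqref{eq:entries}.
\end{proof}

\subsection{Optimality and uniqueness}
We now use the diagonal of \eqref{eq:schurodd} to compare $\beta_i$ with $\beta_0$. Write $c_i=\beta_i\varepsilon_i+C_i$, where $\varepsilon_i$ is the $i$th standard basis vector and $C_i$ is the $i$th row of $C$. By Lemma~\ref{lem:entries}, \eqref{eq:sigma}, and $(B_Q)_{ii}=0$, each of the quantities
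\[
|C_i|^2,\qquad|B_Q\varepsilon_i|^2,\qquad c_i^\tp B_Qc_i
\]
is $O(\sigma_i/n)$. The same then holds for $|B_Qc_i|^2$. Since $K=I+B_Q+B_QKB_Q$, we obtain
\[
1+\frac{U_i^2}T=c_i^\tp Kc_i\le\beta_i^2+O(\sigma_i/n).
\]
Let $T_0=1/\tau+n$. We have $U_i\ge1+\beta_i$ and $0\le T-T_0=\one^\tp B_Q\omega=O(\sigma)$. Hence the function
\[
\psi(\beta)=\beta^2-1-\frac{(1+\beta)^2}{T_0}
\]
satisfies $\psi(\beta_i)\ge-O(\sigma_i/n+\sigma/n^2)$.

For the Ericsson--Zinoviev code itself we have $B_Q=C=0$, and \eqref{eq:schurodd} gives $\psi(\beta_0)=0$. For large $n$ the numbers $\beta_0$ and $\beta_i$ lie in $[0.9,1.1]$, and $\psi'\ge1$ on this interval. It follows that
\[
(\beta_0-\beta_i)_+=O(\sigma_i/n+\sigma/n^2).
\]
These numbers are $O(1/n)$, and their sum is $O(\sigma/n)$. By \eqref{eq:mainodd}, \eqref{eq:weights}, and \eqref{eq:sigma},
\[
|z|^2+(\beta_0-\kappa)V+S_C+\kappa S_Q\le O(1/n)\,(V+S_C+S_Q).
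\]
Since $n\kappa\to\infty$ and $\beta_0-\kappa\to1$, for large $n$ we must have $z=0$ and $V=S_C=S_Q=0$. Thus $f=\one$ and $B_Q=C=0$. Then \eqref{eq:schurodd} gives $\psi(\beta_i)=0$, so $\beta_i=\beta_0$ for all $i$.

The Gram matrix of the basis $q_1,\dots,q_n$ and the inner products of each $p_i$ with this basis are now the same as in the Ericson--Zinoviev code. Because $z=0$ and $b>0$, the point $e$ is the vector of length $\sqrt{1+\tau}$ in the direction of $-\sum_iq_i$, as it is in that code. The two codes are therefore isometric, which proves Theorem~\ref{thm:odd}.\qed

\begin{thebibliography}{99}

\bibitem{BV08} C.~Bachoc and F.~Vallentin, \emph{New upper bounds for kissing numbers from semidefinite programming}, J. Amer. Math. Soc. \textbf{21} (2008), 909--924.

\bibitem{BV09} C.~Bachoc and F.~Vallentin, \emph{Optimality and uniqueness of the $(4,10,1/6)$ spherical code}, J. Combin. Theory Ser. A \textbf{116} (2009), 195--204.

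\bibitem{Bal} I.~Balla, preprint on spherical and binary codes just beyond the Rankin and Plotkin ranges. (Quoted from memory; no result from it is used in the proofs.)

\bibitem{BC} B.~Bukh and C.~Cox, \emph{Nearly orthogonal vectors and small antipodal spherical codes}, Israel J. Math. \textbf{238} (2020), 359--388.

\bibitem{CLL} H.~Cohn, D.~de Laat, and N.~Leijenhorst, \emph{Optimality of spherical codes via exact semidefinite programming bounds}, arXiv:2403.16874, 2024.

\bibitem{DGS} P.~Delsarte, J.~M. Goethals, and J.~J. Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{EZ} T.~Ericson and V.~Zinoviev, \emph{Codes on Euclidean spheres}, North-Holland, Amsterdam, 2001.

\bibitem{Kup} W.~Kuperberg, \emph{Optimal arrangements in packing congruent balls in a spherical container}, Discrete Comput. Geom. \textbf{37} (2007), 205--212.

\bibitem{LMM} D.~de Laat, F.~C. Machado, and W.~de Muinck Keizer, \emph{The Lasserre hierarchy for equiangular lines with a fixed angle}, arXiv preprint, 2022.

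\bibitem{LV} D.~de Laat and F.~Vallentin, \emph{A semidefinite programming hierarchy for packing problems in discrete geometry}, Math. Program. \textbf{151} (2015), 529--553.

\bibitem{Lev} V.~I. Levenshtein, \emph{Universal bounds for codes and designs}, Handbook of coding theory, North-Holland, Amsterdam, 1998, pp.~499--648.

\bibitem{Pol} A.~Polyanskii, \emph{On almost-equidistant sets}, Linear Algebra Appl. \textbf{563} (2019), 220--230.

\bibitem{Ran} R.~A. Rankin, \emph{The closest packing of spherical caps in $n$ dimensions}, Proc. Glasgow Math. Assoc. \textbf{2} (1955), 139--144.

\bibitem{Ros} M.~Rosenfeld, \emph{Almost orthogonal lines in $E^d$}, Applied geometry and discrete mathematics, DIMACS Ser. Discrete Math. Theoret. Comput. Sci., vol.~4, Amer. Math. Soc., 1991, pp.~489--492.

\bibitem{SW} K.~Sch\"utte and B.~L. van der Waerden, \emph{Auf welcher Kugel haben 5, 6, 7, 8 oder 9 Punkte mit Mindestabstand Eins Platz?}, Math. Ann. \textbf{123} (1951), 96--124.

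\end{thebibliography}

\end{document}
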